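\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Nbb}{\mathbb{N}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}

\title[Amenable groups of type $\FP_2$]
{Amenable groups of type $\FP_2$ which are not finitely presented}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We will show that every countable amenable group is contained in an amenable group of type $\FP_2$.
The same holds for elementary amenable groups and for groups without nonabelian free subgroups.
Consequently there are continuum many elementary amenable groups of type $\FP_2$, and this
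condition is strictly weaker than finite presentability in each of the three classes.
The construction rests on a rewriting relation of the kind used by Lodha and Moore,
with a Houghton group in the role of Thompson's group $F$.
\end{abstract}

\maketitle

\section{Introduction}

The condition $\FP_2$ is the homological counterpart of finite presentability:
a quotient $E/R$ of a free group of finite rank is \emph{of type $\FP_2$} if
$R/[R,R]$ is finitely generated as a module over $E/R$.
Every finitely presented group has this property, and for many years it was unknown whether
any other group does.
Bestvina and Brady found the first examples in 1997 \cite{BB}.
Leary later showed that there are continuum many \cite{Leary1} and that every countable group
is contained in a group of type $\FP_2$ \cite{Leary2}.
Recently Bartholdi and Mikhailov extended the latter theorem to $\FP_n$ for each $n$ \cite{BM}.
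As far as we know, however, all previous examples of groups which are of type $\FP_2$ and
not finitely presented contain nonabelian free subgroups.

For amenable groups the known results point the other way.
In 1980, Bieri and Strebel proved that metabelian groups of type $\FP_2$ are finitely
presented \cite{BS2}, and the same is true of elementary amenable groups of type $\FP_\infty$
\cite{Krop}\cite{KMN}.
How far the theorem of Bieri and Strebel extends is an old question.
It is classically asked for soluble groups, and to our knowledge it has been open as well for
elementary amenable groups, for amenable groups, and even for groups without free subgroups.
The usual embedding techniques do not help here because, as Ol'shanskii and Sapir point out
\cite{OS}, amalgams and nonascending HNN extensions create free subgroups.
The same obstacle underlies the question of which groups embed in finitely presented
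amenable groups (see \cite[Problem 1.7]{OO} and \cite{BGH}).

We will show that the two finiteness conditions differ in all three of these larger classes.
Call a class of groups \emph{admissible} if it contains the finite groups and the abelian groups
and is closed under taking subgroups, quotients, extensions, and directed unions.
The elementary amenable groups form the smallest admissible class.
The amenable groups and the groups without nonabelian free subgroups form two more (see \cite{Chou}).

\begin{thm}\label{main}
If $\Ccal$ is an admissible class, then every countable group in $\Ccal$ embeds in a group of
type $\FP_2$ which belongs to $\Ccal$.
\end{thm}

\begin{cor}\label{many}
There are continuum many isomorphism types of elementary amenable groups of type $\FP_2$.
The same is true of nonamenable groups of type $\FP_2$ without nonabelian free subgroups.
In each case all but countably many are not finitely presented.
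\end{cor}

Our starting point is Lodha and Moore's finitely presented solution to the von Neumann-Day
problem \cite{LM}.
Their group has localized generators $y_s$, which fall into finitely many conjugacy classes under
Thompson's group $F$, commute when their supports are disjoint, and obey the rule
\[
y_s = x_s\, y_{s0}\, y_{s10}^{-1}\, y_{s11}.
\]
This rule rewrites a generator in terms of generators at a finer scale, and it allows finitely many
relations to govern all scales without producing a free subgroup.
We will use a presentation of the same shape, except that the positions are permuted by a
Houghton group and the scale is changed by a single stable letter.
This makes it possible to impose infinite families of commutation relations inside any admissible class.
Those relations do not mention the relators of the group being embedded.
The relators are supplied afterward by killing perfect subgroups.

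Several other ingredients are borrowed.
Rewriting rules in Thompson-like groups go back to Scott \cite{Scott}.
Grigorchuk \cite{Grig} used an ascending HNN extension to absorb the iterates of one substitution, and
Bartholdi \cite{Bart} studied presentations built from several substitutions.
Recording arbitrary information in perfect normal subgroups is Leary's idea
\cite{Leary1}\cite{Leary2}.
The perfect subgroups which we use come from Sidki's weak commutativity construction \cite{Sidki}, and
our use of sparsely supported functions follows B.~H.~Neumann and H.~Neumann \cite{NN}.

Theorem \ref{main} cannot be extended in two natural directions.
For elementary amenable groups, $\FP_2$ cannot be replaced by $\FP_\infty$, by the result quoted above.
The theorem also fails for soluble groups: a finitely presented group has at most one soluble quotient
with perfect kernel, so by Theorem \ref{fp2} there are only countably many soluble groups of type $\FP_2$.
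We do not decide whether all of these are finitely presented, nor whether Theorem \ref{main}
holds for $\FP_n$ when $3 \leq n < \infty$.

Section \ref{prelim} collects background material and reduces the theorem to a convenient family of groups.
The presentations are given in Section \ref{presentation}.
In Section \ref{model} we write the relators of a group along a line and list some relations
satisfied by the resulting functions.
Section \ref{sufficient} shows that these relations are enough, and completes the proof.

\section{Preliminaries}\label{prelim}

An admissible class $\Ccal$ is fixed from now on.
Groups act on the right, $g^h = h^{-1}gh$, $[g,h] = g^{-1}g^h$, and $B' = [B,B]$.
If $Q$ acts on a set $X$, then $P \wr_X Q$ is the restricted wreath product.
We write $g_p$ for the copy of $g \in P$ at $p \in X$, so that $(g_p)^h = g_{p.h}$ for $h \in Q$.
Throughout, $K$ denotes $\Alt(5)$.
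The product $P \wr K$ is formed using the action on $\{1,\ldots,5\}$, whose elements we call \emph{sheets}.

We will also use the unrestricted product $P^\Zbb \rtimes \langle t \rangle$, in which $f^t(n) = f(n-1)$.
If $x \in P$ and $U \subseteq \Zbb$, then $x\one_U$ is the function equal to $x$ on $U$ and trivial elsewhere.
A nonzero integer can be written as $2^k - 2^l$ in at most one way.
Hence two distinct translates of $\{2^k : k \geq 0\}$ have at most one point in common.

Three elementary facts about perfect groups will be needed.
First, a group generated by perfect subgroups is perfect.
Thus normal closures of perfect subgroups are perfect, and every group has a largest perfect subgroup.
This subgroup is characteristic and the quotient by it has no nontrivial perfect subgroup.
Second, if $B = B'Z$ with $Z$ central, then $B'$ is perfect.
Third, the second center of a perfect group equals its center, since for $z$ in the second center
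$g \mapsto [z,g]$ is a homomorphism into an abelian group.

\begin{thm}[see \cite{BS1}]\label{fp2}
A group is of type $\FP_2$ if and only if it is the quotient of a finitely presented group by a
perfect normal subgroup.
\end{thm}

Let $X = \Nbb \times \{1,2,3\}$, regarded as three rays.
The \emph{Houghton group} $\Hcal$ consists of the permutations of $X$ which agree with a translation
on each ray outside a finite set.
It is an extension of the group of finitely supported permutations by $\Zbb^2$, so it belongs to $\Ccal$.
It acts $2$-transitively, its point stabilizers are isomorphic to $\Hcal$, and it is finitely
presented by a theorem of Brown \cite{Brown}.
The next result therefore applies to it.

\begin{thm}[\cite{Corn}]\label{wreath}
Suppose that $P$ and $Q$ are finitely presented and that $Q$ acts on $X$ with finitely generated
point stabilizers and finitely many orbits on $X \times X$.
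Then $P \wr_X Q$ is finitely presented.
\end{thm}

If $C$ is a group and $a \mapsto \bar a$ is an isomorphism onto a second copy $\bar C$, then Sidki's group
$\chi(C)$ is the quotient of $C * \bar C$ by the relations $[a,\bar a] = 1$ for $a \in C$.
There is a homomorphism $\rho : \chi(C) \to C \times C \times C$ given by
\[
\rho(a) = (a,a,1) \qquad\qquad \rho(\bar a) = (1,a,a).
\]
The following lemma is essentially contained in \cite{Sidki}; we include a proof.

\begin{lem}\label{sidki}
If $C$ is finite and perfect, then $\rho$ is onto and the preimages of
$1 \times C \times 1$ and $1 \times 1 \times C$ are perfect.
\end{lem}

\begin{proof}
Multiplying the relation $ab\bar a\bar b = \bar a \bar b ab$ by $(a \bar a)^{-1}$ on the left and by
$(b \bar b)^{-1}$ on the right gives $[\bar a,b^{-1}] = [a,\bar b^{-1}]$.
Thus $[a,\bar b] = [\bar a,b]$ for all $a$ and $b$.
Now apply the identity $[gh,k] = [g,k]^h[h,k]$ to both sides of $[ac,\bar b] = [\bar a \bar c,b]$.
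The result is $[a,\bar b]^c = [a,\bar b]^{\bar c}$.
So the normal subgroup $D = [C,\bar C]$ is centralized by the normal closure $B$ of the elements $c\bar c^{-1}$.

The outer two coordinates of $\rho$ identify $\chi(C)/D$ with $C \times C$, and the middle coordinate
identifies $\chi(C)/B$ with $C$.
In particular $\ker \rho = B \cap D$.
Since $C$ is perfect, $D$ maps onto $\chi(C)/B$.
It follows that $\rho$ is onto and that $\chi(C) = BD$, so $\ker \rho$ is central.

Let $N$ be either of the preimages in the statement.
Then $N = N' \ker\rho$, and so $Q = \chi(C)/N'$ is a central extension of $\chi(C)/N = C \times C$.
In both cases $\bar C$ maps onto a direct factor of $C \times C$.
The image of $\bar C$ in $Q$ is then the commutator subgroup of the preimage of that factor, and hence
is normal.
As $Q$ is generated by the images of $C$ and $\bar C$, it has order at most $|C|^2$.
Therefore $N' = N$.
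\end{proof}

Our construction will recover a group only up to a central extension, and it requires generators
of a special form.
The last lemma of this section shows that neither is a real restriction.

\begin{lem}\label{reduction}
For every countable $A \in \Ccal$ there is a nontrivial group $G \in \Ccal$, generated by finitely many
finite perfect subgroups, such that $A$ embeds in every central extension of $G$.
\end{lem}

\begin{proof}
We use three constructions, each applied to a countable group $B \in \Ccal$.

Let $B^* \leq B^\Zbb \rtimes \langle t \rangle$ be generated by $t$ and the functions
$b^+ = b\one_{[0,\infty)}$.
This is an extension of $\bigoplus_\Zbb B$ by $B \times \Zbb$, so it is in $\Ccal$.
It is finitely generated if $B$ is.
Since $b\one_{\{0\}} = b^+((b^+)^t)^{-1}$ is a commutator, $B$ embeds in $(B^*)'$.

Next list $B$ as $b_0,b_1,\ldots$ and let $f$ take the value $b_k$ at $2^k$ and be trivial elsewhere.
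Set $B^\dagger = \langle f,t \rangle$.
Modulo finitely supported functions the translates of $f$ commute, so $B^\dagger \in \Ccal$.
For $k \neq l$, the commutator of the translates of $f$ by $-2^k$ and $-2^l$ is $[b_k,b_l]\one_{\{0\}}$.
Thus $B'$ embeds in the $2$-generated group $B^\dagger$.

Lastly, if $B$ has a finite generating set $T$, let $B^\sharp \leq B \wr K$ be generated by $K$ and its
conjugates by the elements $b_1$ with $b \in T$.
Here subscripts indicate sheets.
If $1.k = i$, then $[k,b_1] = b_i^{-1}b_1$.
So for $i = 2,3$, the group $B^\sharp$ has a subgroup which is supported on sheets $1$ and $i$ and projects
onto $B$ on sheet $1$.
Taking commutators of these two subgroups shows that $B'$ embeds in $B^\sharp$.

Applying $*$, $\dagger$, $*$, and $\sharp$ in turn, we see that every countable group in $\Ccal$ embeds in a
nontrivial group in $\Ccal$ generated by finitely many copies of $K$.
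In particular $A$ embeds in a countable perfect group $B \in \Ccal$, and $B^*$ embeds in a group $G$ of the
required form.
It remains to embed $B$ in an arbitrary central extension of $B^*$.

In such an extension choose lifts $\hat t$ of $t$ and $\hat b$ of $b^+$, and put
$\sigma(b) = \hat b\,(\hat b^{\hat t})^{-1}$.
This is a lift of $b\one_{\{0\}}$ which does not depend on the choices.
For fixed $b$, the map $c \mapsto [\sigma(c),\hat b^{\hat t}]$ is a homomorphism from $B$ into the center,
and so it is trivial.
Hence
\[
\sigma(bc) = \hat b\, \sigma(c)\, (\hat b^{\hat t})^{-1} = \sigma(b)\sigma(c),
\]
and $\sigma$ is an embedding.
\end{proof}

\section{The presentations}\label{presentation}

Let $P$ be a finitely presented group, let $R$ be a finite subset of $P$, and let
$\varphi_0,\ldots,\varphi_{d-1}$ be endomorphisms of $P$ with $\varphi_0$ the identity.
A normal subgroup of $P$ is \emph{invariant} if each $\varphi_i$ maps it into itself.
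We would like to kill all iterated images of $R$ by means of finitely many relations.
Adding a stable letter for each endomorphism would create a free subgroup.
Instead we will apply all of the endomorphisms at once, at different positions.

For $p = (n,j) \in X$ and $0 \leq i < d$, set $p*i = (dn+i,j)$.
This defines a bijection from $X \times \{0,\ldots,d-1\}$ to $X$, and the formula
\[
(p*i).\delta(h) = (p.h)*i
\]
defines an injective endomorphism $\delta$ of $\Hcal$.
Let $\Delta$ be the group generated by the elements of $\Hcal$, symbols $g_p$ for $g \in P$ and $p \in X$,
and one further letter $u$, subject to the following relations:
\begin{enumerate}
\item \label{tables} the relations of $\Hcal$, and $g_p g'_p = (gg')_p$;
\item \label{conj} $g_p h = h g_{p.h}$ for $h \in \Hcal$;
\item \label{disj} $g_p g'_q = g'_q g_p$ whenever $p \neq q$;
\item \label{scale} $h^u = \delta(h)$ for $h \in \Hcal$;
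\item \label{rw} $(g_p)^u = \varphi_0(g)_{p*0}\, \varphi_1(g)_{p*1} \cdots \varphi_{d-1}(g)_{p*(d-1)}$;
\item \label{kill} $r_p = 1$ for $r \in R$.
\end{enumerate}
Relation (\ref{rw}) is our version of the rewriting rule of \cite{LM}.

The first three families present $W = P \wr_X \Hcal$, which is finitely presented by Theorem \ref{wreath}.
The right sides of (\ref{scale}) and (\ref{rw}) define an endomorphism $\Psi$ of $W$.
These two families say that $w^u = \Psi(w)$, and it is enough to require this for $w$ in a finite
generating set.
By (\ref{conj}), the last family is needed for only one $p$.
Thus $\Delta$ is finitely presented.

Let $N_1$ be the least invariant normal subgroup of $P$ containing $R$, and let $\overline W$ be the image of
$W$ in $\Delta$.

\begin{lem}\label{central}
If $g \in N_1$ and $p \in X$, then $g_p$ is central in $\overline W$.
\end{lem}

\begin{proof}
Let $Z$ consist of those $g \in P$ for which $g_p$ is central in $\overline W$.
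By (\ref{conj}), this does not depend on $p$, and $g_p = g_q$ for all $g \in Z$ and $p,q \in X$.
Since $Z$ is a normal subgroup containing $R$, it suffices to prove that it is invariant.

Let $g \in Z$ and $p \neq q$.
Conjugating $g_p = g_q$ by $u$ yields
\[
\prod_{i<d} \varphi_i(g)_{p*i} = \prod_{i<d} \varphi_i(g)_{q*i},
\]
an equation involving $2d$ distinct positions.
Fix $i$ and write $f = \varphi_i(g)$ and $v = p*i$.
The equation expresses $f_v$ as a product of generators at the other $2d-1$ positions.
By (\ref{disj}), $f_v$ then commutes with the generators at $v$, as well as with those at all other positions.
If $v'$ is not one of the $2d$ positions, the transposition of $v$ and $v'$ commutes with this product,
so $f_{v'} = f_v$.
By $2$-transitivity, $f$ has the same copy at every position.
Hence $f_v$ commutes with $\Hcal$ too, and $f \in Z$.
\end{proof}

\begin{prop}\label{engine}
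Suppose that $N_2$ is an invariant normal subgroup of $P$ containing $N_1$, that $N_2/N_1$ is perfect,
and that $P/N_2 \in \Ccal$.
Then there are a group $\Gamma \in \Ccal$ of type $\FP_2$ and a homomorphism $\iota : P \to \Gamma$ with
$[N_2,P] \leq \ker \iota \leq N_2$.
\end{prop}

\begin{proof}
Fix $p \in X$ and let $\overline N_2$ be the image of $N_2$ in $\Delta$ under $g \mapsto g_p$.
Since $N_2 = N_1 N_2'$ and the image of $N_1$ is central in $\overline W$, the commutator subgroup of
$\overline N_2$ is perfect.
Let $\Gamma$ be the quotient of $\Delta$ by its normal closure, and put $\iota(g) = g_p$.
By Theorem \ref{fp2}, $\Gamma$ is of type $\FP_2$.

Let $W_0$ be the image of $W$ in $\Gamma$.
The group $\iota(N_2) = \iota(N_1)$ is central in $W_0$, which shows that $[N_2,P] \leq \ker\iota$.
It also shows that $W_0$ is a central extension of a quotient of $W_2 = (P/N_2) \wr_X \Hcal$, so $W_0 \in \Ccal$.
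Because $W_0^u \leq W_0$, the increasing union of the groups $u^n W_0 u^{-n}$ is a normal subgroup of
$\Gamma$ with cyclic quotient.
Therefore $\Gamma \in \Ccal$.

Finally, since $N_2$ is invariant, $\Psi$ induces an endomorphism of $W_2$.
It is injective because $\delta$ is injective and $\varphi_0$ is the identity.
The corresponding ascending HNN extension contains $W_2$ and satisfies all of the relations of $\Gamma$.
Hence $\ker \iota \leq N_2$.
\end{proof}

Only one choice of endomorphisms will be needed.
If $x$, $y$, and $\tau$ are elements of a group, the \emph{lamplighter relations} for $(x,y,\tau)$ are
\[
[x,y^{\tau^n}] = [x,x^{\tau^n}] = [y,y^{\tau^n}] = 1 \qquad (n \in \Zbb).
\]
They say that the conjugates of $x$ and $y$ by powers of $\tau$ all commute.

\begin{prop}\label{lamplighter}
Let $E$ be a free group of finite rank.
Suppose that $M_1$ is the normal subgroup of $E$ given by finitely many relations together with the
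lamplighter relations for finitely many triples.
Suppose that $M_2$ is a normal subgroup of $E$ containing $M_1$, that $M_2/M_1$ is perfect, and that
$E/M_2 \in \Ccal$.
Then some group in $\Ccal$ of type $\FP_2$ contains a central extension of $E/M_2$.
\end{prop}

\begin{proof}
Let $E_0$ be free on $\{x,y,\tau\}$ and let $J$ be the normal subgroup given by the lamplighter relations for
$(x,y,\tau)$, so that $E_0/J = \Zbb^2 \wr \Zbb$.
Consider the four endomorphisms $\alpha$ of $E_0$ given by
\[
y \mapsto y^{\tau} \qquad y \mapsto y^{\tau^{-1}} \qquad y \mapsto x \qquad x \mapsto y,
\]
where the generators not shown are fixed.
Each maps $J$ into itself, and every defining relator of $J$ is obtained by applying a sequence of them to $[x,y]$.
For each of the given triples, let $\theta : E_0 \to E$ send $(x,y,\tau)$ to that triple.

Set $P = E \times E_0$.
For the $\varphi_i$ take the identity, the maps $(e,e_0) \mapsto (1,\alpha(e_0))$, and the maps
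$(e,e_0) \mapsto (\theta(e_0),1)$.
Let $R$ consist of the finitely many given relators in $E$ and the element $[x,y]$ of $E_0$.
Any invariant normal subgroup containing $R$ contains $J$, and hence contains $M_1$.
Conversely, $M_1 \times J$ and $M_2 \times J$ are invariant.
So $N_1 = M_1 \times J$, and Proposition \ref{engine} applies with $N_2 = M_2 \times J$.
The group $\iota(E)$ is a central extension of $E/M_2$.
\end{proof}

\section{Relators along a line}\label{model}

In this section and the next, $G \in \Ccal$ is a nontrivial group generated by finitely many finite perfect
subgroups.
We will describe a group $H$ of functions which contains $G$, and then a cover of $H$ to which
Proposition \ref{lamplighter} can be applied.

Let $S$ be the set of nonidentity elements of the given finite subgroups.
For each $s \in S$, choose one of these subgroups $C_s$ containing $s$.
By a \emph{relator} we will now mean a nonempty positive word in $S$ whose value in $G$ is the identity.
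Since $S$ is closed under inversion, the relators give a presentation of $G$.
List them as $r_0,r_1,\ldots$ and form the infinite word
\[
\omega = \#\, r_0\, \#\, r_1\, \#\, r_2\, \# \cdots
\]
in the alphabet $S \cup \{\#\}$.
The list is not required to be computable.
For each symbol $a$, define
\[
D_a = \{2^k : \omega(k) = a\}.
\]
Note that if $(a,m) \neq (b,n)$, then $D_a + m$ and $D_b + n$ share at most one point.

Let $L = G \wr K$ and identify $G$ with its copy on sheet $1$.
Set $C_\# = 1$, and for each symbol $a$ put $L_a = \langle C_a,K \rangle = C_a \wr K$.
Each $L_a$ is finite and perfect.
Define $H$ to be the subgroup of $L^\Zbb \rtimes \langle t \rangle$ generated by $t$ and the functions
$x\one_{\{0\}}$ and $x\one_{D_a}$, where $a$ is a symbol and $x \in L_a$.

Let $E$ be the free group on $t$ and corresponding letters $x_0$ and $x_{D_a}$, and let $M$ be the kernel of the
natural map from $E$ onto $H$.
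There is a single letter $x_0$ for each $x \in \bigcup_a L_a$.
We write $x_n$ and $x_{D_a+n}$ for the conjugates of $x_0$ and $x_{D_a}$ by $t^n$.
Let $\gamma \in K$ be the cycle $(1\,2\,3)$ and set
\[
\lambda = \prod_{s \in S} s_{D_s} \qquad\qquad \tau = \lambda t \qquad\qquad g = \gamma_{D_\#},
\]
where the product is taken in some fixed order.
Let $M_1$ be the normal subgroup of $E$ given by the following relations:
\begin{enumerate}
\item[(i)] for each $a$, the maps $x \mapsto x_0$ and $x \mapsto x_{D_a}$ are homomorphisms on $L_a$;
\item[(ii)] the lamplighter relations for $(x_U,y_V,t)$, whenever $x_U$ and $y_V$ are letters
for which $x$ and $y$ commute in $L$;
\item[(iii)] the lamplighter relations for $(g,g,\tau)$.
\end{enumerate}
These have the form required in Proposition \ref{lamplighter}.

One may picture $\tau$ as moving along the line and multiplying sheet $1$ by each letter that it passes.
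Relation (iii) expresses that nothing has changed between one occurrence of $\#$ and another.
To make this precise, observe that for $n > 0$
\[
\tau^n = \mu_n t^n \qquad \text{where} \qquad \mu_n = \lambda\, \lambda^{t^{-1}} \cdots \lambda^{t^{-(n-1)}}.
\]
Thus (iii) is equivalent to the family of relations
\begin{equation}\tag{$*$}\label{twist}
[g^{\mu_n},g^{t^{-n}}] = 1 \qquad (n > 0).
\end{equation}

\begin{lem}
The relations {\rm (i)--(iii)} hold in $H$.
\end{lem}

\begin{proof}
This is clear for (i) and (ii).
The two functions in (\ref{twist}) are both nontrivial at $j$ only if $j$ and $j+n$ lie in $D_\#$.
In that case $\mu_n(j) = \lambda(j)\lambda(j+1)\cdots\lambda(j+n-1)$ is the value of a product of consecutive
relators, which is the identity.
So both functions take the value $\gamma$ at $j$.
\end{proof}

Thus $M_1 \leq M$.
Define $M_2$ by letting $M_2/M_1$ be the largest perfect subgroup of $M/M_1$.
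This is normal in $E$, and we set $\tilde H = E/M_2$.
All that we will use about $\tilde H$ is that it satisfies (i)--(iii), that it maps onto $H$, and that
\emph{a perfect subgroup of $\tilde H$ with trivial image in $H$ is trivial}.
Let $\tilde G$ be the subgroup of $\tilde H$ generated by $\{s_0 : s \in S\}$.

\begin{thm}\label{cover}
The group $\tilde H$ belongs to $\Ccal$, and $\tilde G$ is a central extension of $G$.
\end{thm}

\section{Sufficiency of the relations}\label{sufficient}

This section is devoted to Theorem \ref{cover}, and all computations take place in $\tilde H$.
We will proceed in three stages.
First, Lemma \ref{sidki} will show that $\tilde H$ detects when supports are disjoint or nested.
Next we will deduce that $\tilde H$ has a normal subgroup generated by commuting factors indexed by $\Zbb$,
and that the quotient is elementary amenable.
Relation (iii) will then impose the relators of $G$ on each factor, modulo its center.

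\begin{defn}
Let $a$ be a symbol and $U \subseteq \Zbb$.
A \emph{lamp of type $a$ on $U$} is a homomorphism $x \mapsto x_U$ from $L_a$ to $\tilde H$ such that,
for each $x$:
\begin{itemize}
\item the image of $x_U$ in $H$ is $x\one_U$;
\item $x_U$ is a product of conjugates, by powers of $t$, of letters $x_V$ with this same $x$ and
of their inverses.
\end{itemize}
\end{defn}

By (i), $x \mapsto x_n$ is a lamp of any type on $\{n\}$ and $x \mapsto x_{D_a+n}$ is a lamp of type $a$ on $D_a+n$.
The restriction of any lamp to $K$ is a lamp of type $\#$.
Notice also that, by (ii), elements $x_U$ and $y_V$ of any two lamps commute whenever $x$ and $y$ commute in $L$.

\begin{lem}\label{sametype}
Suppose that two lamps of the same type are given, on $U$ and on $V$.
If $U$ and $V$ are disjoint, then their images commute.
If $V \subseteq U$, then $x \mapsto x_U x_V^{-1}$ is a lamp of that type on $U \setminus V$.
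\end{lem}

\begin{proof}
Let $a$ be the type.
Since $x_U$ commutes with $x_V$, there is a homomorphism $\chi(L_a) \to \tilde H$ with
$x \mapsto x_U$ and $\bar x \mapsto x_V$.
Its composition with the map to $H$ factors through $\rho$: the three coordinates of $L_a^3$ give the values of a
function on $U \setminus V$, on $U \cap V$, and on $V \setminus U$.

If $U \cap V$ is empty, then $\rho^{-1}(1 \times L_a \times 1)$ has trivial image in $H$.
It is perfect by Lemma \ref{sidki}, so its image in $\tilde H$ is trivial as well.
Our homomorphism therefore factors through $L_a \times L_a$, with $x_U$ and $x_V$ the images of $(x,1)$ and $(1,x)$.
If $V \subseteq U$, the same argument applies to the third coordinate.
Now $x_U$ and $x_V$ are the images of $(x,x)$ and $(1,x)$, so $x \mapsto x_Ux_V^{-1}$ is a homomorphism.
The other requirements of a lamp are immediate.
\end{proof}

\begin{lem}\label{disjoint}
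Lamps of arbitrary types on disjoint sets have commuting images.
\end{lem}

\begin{proof}
Suppose that the lamps have types $a$ and $b$ and lie on $U$ and $V$ respectively.
By Lemma \ref{sametype}, $k_U$ commutes with $y_V$ for all $k,y \in K$.

Let $c \in C_a$ and let $y \in K$ be a $3$-cycle.
Choose $k \in K$ such that $y$ fixes the sheet $1.k$.
Then $y$ commutes with $c^k$ in $L$, so $y_V$ commutes with $(c^k)_U$.
It also commutes with $k_U$, and hence with $c_U$.
Since $3$-cycles generate $K$, the whole of the first lamp commutes with $y_V$ for every $y \in K$.
Symmetrically, the whole of the second lamp commutes with $k_U$ for every $k \in K$.

It remains to consider $c \in C_a$ and $e \in C_b$.
Choose $k \in K$ which moves sheet $1$.
Then $c$ commutes with $e^k$ in $L$.
So $c_U$ commutes with both $(e^k)_V$ and $k_V$, and therefore with $e_V$.
\end{proof}

Let $\Lambda_n$ be the subgroup generated by all of the elements $x_n$, and let $N$ be generated by all of the $\Lambda_n$.
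By Lemma \ref{disjoint}, $\Lambda_m$ and $\Lambda_n$ commute when $m \neq n$.

\begin{lem}\label{action}
Conjugation by $x_{D_a+m}$ acts on $\Lambda_n$ as conjugation by $x_n$ if $n \in D_a+m$, and trivially otherwise.
The subgroup $N$ is normal and $\tilde H/N$ is a quotient of $(\prod_a L_a) \wr \Zbb$.
\end{lem}

\begin{proof}
If $n \notin D_a+m$, apply Lemma \ref{disjoint}.
Otherwise Lemma \ref{sametype} gives a lamp on $U = (D_a+m) \setminus \{n\}$ with $x_{D_a+m} = x_Ux_n$,
and $x_U$ centralizes $\Lambda_n$ by Lemma \ref{disjoint}.
Since $t$ permutes the $\Lambda_n$, it follows that $N$ is normal.

If $(a,m) \neq (b,n)$, then removing at most one point from $D_a+m$ makes it disjoint from $D_b+n$.
As we have just seen, this does not change the lamp on $D_a+m$ modulo $N$.
So the lamps on $D_a+m$ and $D_b+n$ commute modulo $N$, which proves the last assertion.
\end{proof}

\begin{lem}\label{point}
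The group $\Lambda_0$ is a quotient of $\tilde G \wr K$.
\end{lem}

\begin{proof}
It is generated by $\tilde G$ and the elements $k_0$ with $k \in K$.
By (i), the conjugate of $s_0$ by $k_0$ is $(s^k)_0$, which depends only on $s$ and the sheet $1.k$.
By (ii), such elements commute when their sheets are different.
\end{proof}

\begin{lem}\label{relators}
The value in $\tilde G$ of each relator is central in $\tilde G$.
\end{lem}

\begin{proof}
Given a relator, let $j < j+n$ be the elements of $D_\#$ corresponding to the two occurrences of $\#$
which enclose it in $\omega$.
We compute the action of (\ref{twist}) on $\Lambda_j$ using Lemma \ref{action}.
Both $g$ and $g^{t^{-n}}$ act as conjugation by $\gamma_j$.
The element $\lambda^{t^{-i}}$ acts as conjugation by $s_j$ if $j+i \in D_s$ for some $s \in S$, and trivially if
there is no such $s$.
Hence $\mu_n$ acts as conjugation by the given relator, evaluated on the elements $s_j$.

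Translate back to $\Lambda_0$, let $z$ be the value of the relator in $\tilde G$, and write $\gamma$ for $\gamma_0$.
Relation (\ref{twist}) now shows that $[\gamma^z,\gamma]$ is central in $\Lambda_0$.
By Lemma \ref{point}, the elements $z$, $z^\gamma$, and $z^{\gamma^2}$ commute with one another, and the last two
centralize $\tilde G$.
We have $\gamma^z = \gamma w$ with $w = (z^\gamma)^{-1}z$, and so
\[
[\gamma^z,\gamma] = w^{-1}w^\gamma = z^{-1}\,(z^\gamma)^2\,(z^{\gamma^2})^{-1}.
\]
It follows that $z$ centralizes $\tilde G$.
\end{proof}

The map to $H$ restricts to a surjection $\tilde G \to G$ sending $s_0$ to $s$.
Its kernel is the normal closure of the values of the relators, and so is central by Lemma \ref{relators}.
In particular $\tilde G \in \Ccal$.
By Lemma \ref{point}, each $\Lambda_n$ is in $\Ccal$, and hence so is $N$, which is a quotient of their direct sum.
Lemma \ref{action} now shows that $\tilde H \in \Ccal$.
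This proves Theorem \ref{cover}.

We can now deduce Theorem \ref{main}.
Given a countable group $A \in \Ccal$, take $G$ as in Lemma \ref{reduction} and form $\tilde H$.
By Theorem \ref{cover} and Proposition \ref{lamplighter}, some $\Gamma \in \Ccal$ of type $\FP_2$ contains a
central extension of $\tilde H$, and hence a central extension $\hat G$ of $\tilde G$.
The group $\tilde G$ is perfect, being generated by the images of the groups $C_s$.
So $\hat G'$ is perfect and maps onto $G$.
The kernel of this map lies in the second center of $\hat G'$, which equals its center.
Thus $\hat G'$ is a central extension of $G$, and by the choice of $G$ it contains a copy of $A$.

For Corollary \ref{many}, recall that there are continuum many isomorphism types of finitely generated soluble
groups \cite{Hall}.
By Theorem \ref{main}, each of them embeds in an elementary amenable group of type $\FP_2$.
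A countable group has only countably many finitely generated subgroups, so continuum many overgroups are needed.
For the second assertion, first take the direct product of each soluble group with the nonamenable group of
\cite{LM}, and apply Theorem \ref{main} to the class of groups without nonabelian free subgroups.
The last assertion holds because there are only countably many finitely presented groups.

\end{document}
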